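\documentclass[twoside,a4paper,reqno,11pt]{amsart}
\usepackage[top=28mm,right=28mm,bottom=28mm,left=28mm]{geometry}
\usepackage{amsfonts, amsmath, amssymb, hyperref}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\e}{\epsilon}
\renewcommand{\l}{\lambda}
\newcommand{\s}{\sigma}
\renewcommand{\O}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vs}{\vspace{3mm}}

\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
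\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remk}{Remark}

\begin{document}

\title{Finite simple groups, $\frac{3}{2}$-generation and expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Guralnick and Kantor, each nontrivial element $x$ of a non-abelian finite simple group $G$ has a partner $y$ with $G = \la x,y \ra$. We determine when the partner can be chosen so that the Cayley graph is an expander: this is possible precisely when boundedly many conjugates of $x$ generate $G$. Moreover, if $|G|$ is large, then any fixed number of such elements have a common partner of this kind.

As an application, we show that the non-abelian finite simple groups have cubic Cayley graphs forming a single family of expanders. For groups of Lie type of bounded rank, we prove that every nontrivial element forms an expanding pair with almost every element of the group. This strengthens a theorem of Breuillard, Green, Guralnick and Tao, in which both generators are random.
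\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Let $G$ be a non-abelian finite simple group. The $2$-generation of $G$ has been strengthened in two rather different directions, and the purpose of this paper is to bring them together.

The first direction concerns the elements that occur in generating pairs. One says that $G$ has \emph{spread} at least $k$ if any $k$ nontrivial elements $x_1, \ldots, x_k$ have a common partner $y$, meaning that $G = \la x_i,y \ra$ for every $i$. The case $k=1$ is known as \emph{$\frac{3}{2}$-generation}. Dually, a subset of $G$ is \emph{total dominating} if it contains a partner for each nontrivial element. These notions are studied in \cite{BGK,BGH,GSh} and by Burness and Harper in \cite{BH}, which is our starting point.

The second direction concerns the efficiency of generation. For $S \subseteq G$, the \emph{Kazhdan constant} $\kappa(G,S)$ is the largest $\e \geqs 0$ such that
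\[
\max_{s \in S} \|vs - v\| \geqs \e\|v\|
\]
for every vector $v$ in every unitary representation of $G$ without nonzero fixed vectors. It is positive if and only if $S$ generates $G$. For sets $S$ of bounded size, $\kappa(G,S)$ is bounded away from zero if and only if the Cayley graphs are expanders (see \cite[Chapter 4]{Lub}), and in that case they have diameter $O(\log |G|)$.

The basic results in the two directions are as follows.

\begin{thmstar}\label{t:star}
There are absolute constants $k_0$ and $\e_0>0$ such that the following hold for every non-abelian finite simple group $G$.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] For each $1 \ne x \in G$ there exists $y \in G$ with $G = \la x,y \ra$.
\item[{\rm (ii)}] There exists $S \subseteq G$ with $|S| \leqs k_0$ and $\kappa(G,S) \geqs \e_0$.
\end{itemize}
\end{thmstar}

Part (i) was proved by Guralnick and Kantor \cite{GK} and by Stein \cite{Stein}. Part (ii) is the theorem of Kassabov, Lubotzky and Nikolov \cite{KLN}, which incorporates Kassabov's work on alternating groups \cite{Kas} and was completed by Breuillard, Green and Tao \cite{BGT2} for the Suzuki groups. The first statement gives no information on the quality of the generating pair. The second gives no control over the generators, and its proof uses many more than two of them.

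To compare the two statements, we attach two numbers to a nontrivial element $x \in G$:
\[
\kappa(x) = \max_{y \in G}\, \kappa(G,\{x,y\}), \quad \a(x) = \min\{ |S| \,:\, S \subseteq x^G,\; G = \la S \ra\}.
\]
Thus Theorem \ref{t:star}(i) says that $\kappa(x)>0$. The invariant $\a(x)$ was studied by Guralnick and Saxl \cite{GSa}. Our first result shows that it determines whether or not $x$ belongs to an expanding pair.

\begin{theorem}\label{t:main}
There is a function $f \colon \mathbb{N} \to (0,1)$ such that
\[
f(\a(x)) \leqs \kappa(x) \leqs \frac{9}{\a(x)}
\]
for every nontrivial element $x$ of every non-abelian finite simple group.
\end{theorem}

\begin{remk}\label{r:main}
We add some comments on Theorem \ref{t:main}.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (a)}] Given a sequence of elements $x_n \in G_n$, the theorem says that there are partners $y_n$ for which the Cayley graphs are expanders if and only if $\a(x_n)$ is bounded.
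\item[{\rm (b)}] A theorem of Liebeck and Shalev \cite{LSh} gives $\a(x) = O(\log |G|/\log |x^G|)$. So the lower bound applies uniformly to all elements with $|x^G| \geqs |G|^{\delta}$, for any fixed $\delta>0$. On the other hand, $3$-cycles in $A_n$ and transvections in ${\rm L}_n(q)$ lie in no expanding pairs as $n \to \infty$.
\item[{\rm (c)}] The upper bound is elementary, and the content of the theorem is the lower bound. We do not obtain an explicit function $f$, and we leave open the question of whether $\kappa(x) \geqs \a(x)^{-C}$ for an absolute constant $C$.
\end{itemize}
\end{remk}

By choosing $x$ to be a suitable involution, we obtain Theorem \ref{t:star}(ii) with the smallest possible number of generators and the smallest possible valency.

\begin{corol}\label{c:cubic}
There is an absolute constant $\e>0$ such that every non-abelian finite simple group $G$ contains an involution $x$ and an element $y$ with $\kappa(G,\{x,y\}) \geqs \e$. In particular, the non-abelian finite simple groups have cubic Cayley graphs that form a family of expanders.
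\end{corol}

\begin{remk}
Expanding pairs were known to exist in groups of Lie type of bounded rank \cite{BGGT}, and Caprace and Kassabov \cite{CK} have constructed them in alternating groups of certain special degrees. We are not aware of an earlier result that covers all finite simple groups.
\end{remk}

Next we turn to spread. Guralnick and Shalev \cite{GSh} showed that the spread of $G$ need not tend to infinity with $|G|$; for instance, it is bounded for alternating groups of even degree. This phenomenon disappears when $\a$ is bounded, even if we insist on expansion.

\begin{theorem}\label{t:spread}
For all positive integers $a$ and $k$, there exist $\e>0$ and $N$ with the following property. Let $G$ be a non-abelian finite simple group with $|G| \geqs N$, and let $x_1, \ldots, x_k \in G$ be nontrivial elements with $\a(x_i) \leqs a$ for all $i$. Then there exists $y \in G$ such that
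\[
\kappa(G,\{x_i,y\}) \geqs \e \quad \mbox{for all $1 \leqs i \leqs k$.}
\]
\end{theorem}

For alternating groups and classical groups of large rank, our element $y$ has bounded order and lies in a conjugacy class that depends only on $G$, $a$ and $k$. In bounded rank, a random element works.

\begin{theorem}\label{t:rank}
For each $r \geqs 1$ there exist $\e, c, C>0$ with the following property. Let $G$ be a finite simple group of Lie type of rank at most $r$ and let $1 \ne x \in G$. If $y \in G$ is chosen uniformly at random, then
\[
\kappa(G,\{x,y\}) \geqs \e
\]
with probability at least $1-C|G|^{-c}$.
\end{theorem}

Burness and Harper show in \cite{BH} that groups of bounded rank have total dominating sets of bounded size (indeed, sets of conjugate elements). Theorem \ref{t:rank} provides dominating sets that guarantee expansion.

\begin{corol}\label{c:dom}
For each $r \geqs 1$ there exist $\e>0$ and $\gamma$ such that every finite simple group $G$ of Lie type of rank at most $r$ has a subset $S$ of size at most $\gamma$ with the following property: for each $1 \ne x \in G$ there exists $y \in S$ with $\kappa(G,\{x,y\}) \geqs \e$.
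\end{corol}

\begin{remk}
Theorem \ref{t:rank} implies the main theorem of Breuillard, Green, Guralnick and Tao \cite{BGGT}, where $x$ and $y$ are both random. As in that paper, we use the method of Bourgain and Gamburd \cite{BG}. However, the non-concentration estimate in \cite{BGGT} comes from strongly dense free subgroups, and this approach is not directly available when $x$ is fixed. For example, if $x$ is a long root element, then $x$ and $x^y$ generate a small subgroup for every $y$. We use ping-pong over a rational function field instead. The use of ping-pong to escape from subgroups appears in work of Salehi Golsefidy and Varj\'{u} \cite{SV}.
\end{remk}

Let us describe the argument in large rank. We take $y = zt$, where $z$ and $t$ have disjoint supports and bounded coprime orders. Here $z$ acts on a small part $B$ of the natural set or module, and $t$ cyclically permutes a bounded number of blocks that fill the rest. We then position $x$ so that short words in $x$ and $y$ carry $B$ into a fixed union $W$ of four blocks, in a bounded number of \emph{arbitrarily prescribed} ways. In this way we obtain conjugates of $z$ that form an expanding generating set for the group of $W$, and the whole group is a bounded product of conjugates of this subgroup by short words.

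The idea of packing many generators into two by means of disjoint supports goes back to B.H. and H. Neumann \cite{NN}, and it has recently been applied to infinite simple groups in \cite{BDHH}. The use of bounded products to estimate Kazhdan constants follows Shalom \cite{Sha} and \cite{Kas,KLN}. Our main task is to carry this out when one generator is given and its structure is arbitrary. We use Theorem \ref{t:star}, and hence the Classification of Finite Simple Groups.

\vs

\noindent \textbf{Notation.} Groups act on the right and $x^g = g^{-1}xg$. We write $\Alt(A)$ for the group of even permutations supported on a set $A$. Our notation for classical groups follows \cite{KL}.

\section{Methods}\label{s:methods}

\subsection{Kazhdan constants}

Let $G$ be a finite group and let $S \subseteq G$. For $g \in G$, define
\[
d_S(g) = \sup \|vg-v\|,
\]
where the supremum is over all vectors $v$ in unitary representations of $G$ with $\|vs-v\| \leqs 1$ for all $s \in S$. For $X \subseteq G$, set $d_S(X) = \max_{g \in X}d_S(g)$. Clearly $d_S(S) \leqs 1$, $d_S(g^{-1}) = d_S(g)$ and $d_S(gh) \leqs d_S(g)+d_S(h)$.

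\begin{lem}\label{l:d}
The following hold.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] If $X \subseteq H \leqs G$ and $\kappa(H,X) \geqs \e>0$, then $d_S(H) \leqs 2d_S(X)/\e$.
\item[{\rm (ii)}] $\kappa(G,S) \geqs 1/d_S(G)$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), let $v$ be as in the definition of $d_S$ and let $v_1$ be its component orthogonal to the fixed space of $H$. Then $\e\|v_1\| \leqs d_S(X)$, and $\|vh-v\| \leqs 2\|v_1\|$ for $h \in H$. For (ii), note that $\sum_g vg = 0$ in a representation without nonzero fixed vectors. Hence
\[
\|v\| \leqs \max_{g \in G}\|vg-v\| \leqs d_S(G)\max_{s \in S}\|vs-v\|. \qedhere
\]
\end{proof}

\begin{lem}\label{l:conj}
For each $\delta>0$ there exist $J \in \mathbb{N}$ and $\e>0$ with the following property. Let $H$ be a finite quasisimple group, set $\bar{H} = H/Z(H)$ and let $z \in H$ be an element whose image has at least $|\bar{H}|^{\delta}$ conjugates in $\bar{H}$. Then $z$ has conjugates $z_1, \ldots, z_J$ such that $\kappa(H,\{z_1, \ldots, z_J\}) \geqs \e$.
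\end{lem}

\begin{proof}
The main theorem of \cite{LSh} states that if $\mathcal{C}$ is a nontrivial class in $\bar{H}$, then $\mathcal{C}^j = \bar{H}$ for some $j = O(\log |\bar{H}|/\log |\mathcal{C}|)$. So each generator in Theorem \ref{t:star}(ii) is a product of $j = O(1/\delta)$ conjugates of the image of $z$. Lifting these factors gives a set $X$ of at most $J = jk_0$ conjugates of $z$ whose image in $\bar{H}$ has Kazhdan constant at least $\e_1 = \e_0/j$.

Let $U$ be a nontrivial irreducible unitary representation of $H$, so $\dim U \geqs 2$. Let $v \in U$ be a unit vector and let $P$ be the orthogonal projection onto $\la v \ra$. The group $\bar{H}$ acts on $\End(U)$ by conjugation, preserving the Hilbert--Schmidt norm, and $P$ has distance at least $1/\sqrt{2}$ from the scalars. So for some $s \in X$ we have
\[
\e_1/\sqrt{2} \leqs \|P^s-P\| \leqs \sqrt{2}\,\|vs-v\|.
\]
Therefore $\sum_{s \in X}\|vs-v\|^2 \geqs \frac{1}{4}\e_1^2\|v\|^2$ for all $v \in U$. This inequality passes to orthogonal sums, whence $\kappa(H,X) \geqs \e_1/(2\sqrt{J})$.
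\end{proof}

\subsection{The upper bound}

The next argument is in the spirit of Lubotzky and Weiss \cite{LW}.

\begin{prop}\label{p:upper}
If $G$ is a non-abelian finite simple group and $1 \ne x \in G$, then $\kappa(x) \leqs 9/\a(x)$.
\end{prop}

\begin{proof}
Suppose $G = \la x,y \ra$. Set $L = \lfloor \a(x)/2 \rfloor \geqs 1$ and $H = \la y^ixy^{-i} : 0 \leqs i < L \ra$. At least $L$ further conjugates of $x$ must be added to $H$ in order to generate $G$, so $|G:H| \geqs 2^L \geqs 2L$.

The cosets $Hy^i$ with $0 \leqs i<L$ are fixed by $x$. They are also distinct. Indeed, if $y^j \in H$ with $0<j<L$, then $H$ contains $y^ixy^{-i}$ for every integer $i$, so it is normalised by $x$ and $y$, contrary to simplicity.

In the permutation module on the right cosets of $H$, consider the vector
\[
v = \sum_{i=0}^{L-1} \sin\left(\frac{\pi(i+1)}{L+1}\right) Hy^i.
\]
Then $vx=v$ and $\la vy,v \ra \geqs \cos\left(\frac{\pi}{L+1}\right)\|v\|^2$, so $\|vy-v\| \leqs \frac{\pi}{L+1}\|v\|$. Since $v$ is supported on at most half of the cosets, its component orthogonal to the constants has norm at least $\|v\|/\sqrt{2}$. We conclude that $\kappa(G,\{x,y\}) \leqs \sqrt{2}\pi/(L+1) < 9/\a(x)$.
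\end{proof}

\section{Alternating groups}\label{s:alt}

We begin with the alternating groups, where the construction is easiest to see.

\begin{lem}\label{l:altprod}
Let $A_1, A_2, A_3$ be disjoint finite sets with $|A_2| \geqs |A_1|+2$, and set $K_1 = \Alt(A_1 \cup A_2)$ and $K_2 = \Alt(A_2 \cup A_3)$. Then $\Alt(A_1 \cup A_2 \cup A_3) = K_2K_1K_2$.
\end{lem}

\begin{proof}
Given $g$, choose $h \in K_2$ mapping $A_1g \setminus A_1$ into $A_2$, and choose $h' \in K_1$ agreeing with $gh$ on $A_1$. In both cases there are two spare points with which to correct the parity. Then $ghh'^{-1} \in K_2$.
\end{proof}

\begin{prop}\label{p:alt}
For all $a,k \geqs 1$ there exists $\e>0$ such that the following holds when $n$ is sufficiently large. If $x_1, \ldots, x_k \in G = A_n$ each move at least $n/a$ points, then there exists $y \in G$ with $\kappa(G,\{x_i,y\}) \geqs \e$ for all $i$.
\end{prop}

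\begin{proof}
Let $\ell>2k+3$ be a prime that is sufficiently large in terms of $a$ and $k$, assume that $n$ is large in terms of $\ell$, and put $m = \lfloor n/(\ell+3) \rfloor$. Partition the $n$ points as $B \cup V_0$, where $V_0$ is the union of \emph{blocks} $H_c$ of size $m$, indexed by $c \in \Z/\ell\Z$. Then $3m \leqs |B| \leqs 4m$.

Fix $t \in \Alt(V_0)$ of order $\ell$ with $H_ct = H_{c+1}$ for all $c$. Fix $z \in \Alt(B)$ all of whose cycles on $B$ have length $2k+1$ or $2k+3$. We set $y=zt$, noting that $y$ has bounded order and that $z$ and $t$ are powers of $y$. It suffices to show that $y$ works for some simultaneous conjugate of $(x_1, \ldots, x_k)$. Each $x_i$ moves at least $\ell m/a$ points, so by the choice of $\ell$ we may assume that this exceeds any multiple of $m$ that depends only on $k$.

Put $W = H_0 \cup H_1 \cup H_2 \cup H_3$. An injection $B \to W$ carries $z$ to an element of $\Alt(W)$ with at most $m$ fixed points and at most $4m/3$ other cycles, each of length at most $2k+3$. For large $m$, its class has size at least $|\Alt(W)|^{1/3}$. So by Lemma \ref{l:conj}, there are absolute constants $J$ and $\e_1>0$, and injections $\tau_1, \ldots, \tau_J \colon B \to W$, such that the corresponding copies $z_j$ of $z$ satisfy
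\begin{equation}\label{e:altW}
\kappa(\Alt(W),\{z_1, \ldots, z_J\}) \geqs \e_1.
\end{equation}

\vs

\noindent \emph{Step 1. Positioning $B$.} Choose distinct points $\omega_b$ for $b \in B$, one at a time, so that no point is the image of an earlier one under any $x_i^{\pm 1}$. At most $4m(2k+1)$ points are excluded at each stage. So we can also arrange that, for each cycle of $z$ and each $i$, some $b$ in the cycle has $\omega_bx_i \ne \omega_b$. After conjugating, we may assume that $\omega_b = b$. Thus, for each $i$,
\begin{equation}\label{e:altB}
\begin{array}{l}
\mbox{$x_i$ fixes each point of $B$ or maps it into $V_0$, and} \\
\mbox{every cycle of $z$ on $B$ contains a point that $x_i$ maps into $V_0$.}
\end{array}
\end{equation}

\vs

\noindent \emph{Step 2. Transporting $B$.} We construct an element $g \in \Alt(V_0)$ in stages and we write $x_i' = x_i^g$. At each stage, $g$ is a partial injection that is the identity on $B$. Once $g$ has been defined at $\omega$ and $\omega x_i$, we know that $x_i'$ maps $\omega g$ to $\omega x_i g$. We maintain a set of \emph{used} blocks, which contains the image of the part of $V_0$ where $g$ is defined. The number of used blocks will stay bounded in terms of $k$ alone. So for large $\ell$ we can always find four consecutive unused blocks, and a power of $t$ that maps every used block to an unused one.

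First define $g$ on $\bigcup_i Bx_i \setminus B$ in any way, using at most $4k$ blocks. This determines each $x_i'$ on $B$. All later extensions have the following form.

\begin{quote}
Let $P$ and $P'$ be disjoint subsets of the unused blocks, of size at most $4m$, and let $\pi \colon P \to P'$ be a bijection. Then $g$ can be extended so that a given $x_i'$ agrees with $\pi$ on $P$.
\end{quote}

\noindent Indeed, $x_i$ moves so many points that we can choose points $\omega_u$ for $u \in P$, such that all the $\omega_u$ and $\omega_ux_i$ are distinct and outside the current domain of $g$. We then set $\omega_ug = u$ and $\omega_ux_ig = u\pi$.

For each pair $(i,j)$ in turn, we construct an element
\[
w_{ij} = (t^{c_1}zx_i')(t^{c_2}zx_i') \cdots (t^{c_{2k+4}}zx_i')\,t^{c}
\]
that agrees with $\tau_j$ on $B$. To do this, we follow the points of $B$ through the bracketed factors. Before each factor, every one of these points lies in $B$ or in a used block. Choose the next exponent so that the points in $V_0$ are moved to a set $P$ lying in unused blocks. Now $z$ fixes $P$ pointwise, and we extend $g$ so that $x_i'$ maps $P$ into four further consecutive unused blocks. All of these blocks are then declared to be used.

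A point that has entered $V_0$ stays there, so \eqref{e:altB} implies that all the points are in $V_0$ after $2k+3$ factors. In the last bracketed factor, the four new blocks form a set $Wt^{-c}$ and the bijection $\pi$ is arbitrary. So we can ensure that each $b \in B$ arrives at $b\tau_jt^{-c}$, as required.

Each factor at most doubles the number of used blocks and then adds four. There are $kJ(2k+4)$ factors in total, so this number is bounded as claimed. Finally, we extend $g$ to an even permutation of $V_0$.

\vs

\noindent \emph{Step 3. Conclusion.} Fix $i$ and set $S = \{x_i',y\}$. Each $w_{ij}$ is a word of bounded length in $S$ and $z^{w_{ij}} = z_j$. So $d_S(\Alt(W))$ is bounded in terms of $a$ and $k$, by \eqref{e:altW} and Lemma \ref{l:d}(i). The same then holds for each $\Alt(Wt^c)$. For $c = 4, \ldots, \ell-1$ in turn, we apply Lemma \ref{l:altprod} with
\[
A_1 = H_c, \quad A_2 = H_{c-3} \cup H_{c-2} \cup H_{c-1}, \quad A_3 = H_0 \cup \cdots \cup H_{c-4}
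\]
and we deduce that $d_S(\Alt(V_0))$ is bounded. Now $w = w_{i1}$ maps $B$ into $V_0$, and $\Alt(V_0)^w$ is the pointwise stabiliser of $Bw$. A final application of Lemma \ref{l:altprod}, with $A_1 = B$, $A_2 = V_0 \setminus Bw$ and $A_3 = Bw$, shows that $d_S(G)$ is bounded. Now apply Lemma \ref{l:d}(ii).
\end{proof}

\section{Classical groups}\label{s:cla}

There is an additional difficulty for classical groups, because a given element may be unable to move a nondegenerate subspace $B$ into $B^{\perp}$. For example, this happens if $x+x^{-1}$ is a nonzero scalar. We get around this by transporting $B$ with words of the form $xt^{c}x^{-1}$.

\subsection{Preliminaries}

Let $G$ be a finite simple classical group whose natural module has dimension $n$ over $\F$, where $|\F|$ is odd if $G$ is orthogonal and $n$ is odd. For symplectic, unitary and orthogonal groups, let $V$ be the natural module and put $\E=\F$. For linear groups, let $\E = \F \times \F$, with the involution that swaps the factors, and let $V$ be the sum of the natural module and its dual, with the hermitian form
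\[
((v,\varphi),(v',\varphi')) = (\varphi'(v),\varphi(v')).
\]
In this case the isometry group of $V$ is ${\rm GL}_n(\F)$.

In all cases, $\E$ is semisimple and $V$ is a free $\E$-module of rank $n$ with a nondegenerate form. By a \emph{subspace} we mean a free submodule, and its \emph{dimension} is its rank. The \emph{norm} of a vector is the value of the quadratic form in the orthogonal case, and $(v,v)$ otherwise. An \emph{embedding} is an injective linear map that preserves inner products and norms. A \emph{hyperbolic pair} is a pair $e,f$ of vectors of norm $0$ with $(e,f)=1$, and it spans a \emph{hyperbolic plane}.

For a nondegenerate subspace $A$, let $\O(A)$ be the derived subgroup of its isometry group, acting trivially on $A^{\perp}$. This is the usual quasisimple classical group when $\dim A \geqs 7$, and $G$ is the quotient of $\O(V)$ by its centre.

We use the following standard facts (see \cite[Chapter 2]{KL}). For linear groups they are elementary statements about vectors and linear functionals. Here $A$ is any nondegenerate subspace.
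\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[(F1)] $A$ contains an orthogonal sum of at least $\frac{1}{2}\dim A-1$ hyperbolic planes. If $2d \leqs \dim A$, then any $d$ vectors of $A$ lie in a subspace of $A$ of dimension at most $d$, and in a nondegenerate one of dimension at most $2d$.
\item[(F2)] Let $e_{\mu},f_{\mu}$ ($1 \leqs \mu \leqs d$) be mutually orthogonal hyperbolic pairs. For suitable scalars $\theta_{\mu\nu}$, the vectors $e_{\mu}+\sum_{\nu}\theta_{\mu\nu}f_{\nu}$ have any prescribed inner products and norms that are compatible with the type of the form.
\item[(F3)] If $U \leqs A$ and $\dim A \geqs 2\dim U+7$, then every embedding $U \to A$ extends to an element of $\O(A)$.
\item[(F4)] If $A = A_1 \perp A_2$ and $\dim A_2 \geqs 7$, then the pointwise stabiliser of $A_1$ in $\O(A)$ is $\O(A_2)$.
\end{itemize}
Note that (F3) is Witt's lemma, followed by a correction on the orthogonal complement of a nondegenerate subspace containing $U$.

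\begin{lem}\label{l:claprod}
Let $A = A_1 \perp A_2 \perp A_3$ be nondegenerate, with $\dim A_2 \geqs 2\dim A_1+7$, and set $K_1 = \O(A_1 \perp A_2)$ and $K_2 = \O(A_2 \perp A_3)$. Then $\O(A) = K_2K_1K_2$.
\end{lem}

\begin{proof}
Let $g \in \O(A)$. The projection of $A_1g$ to $A_2 \perp A_3$ lies in a subspace of dimension at most $\dim A_1$, and this subspace embeds in $A_2$ by (F1) and (F2). So by (F3), there exists $h \in K_2$ with $A_1gh \leqs A_1 \perp A_2$, and then there exists $h' \in K_1$ agreeing with $gh$ on $A_1$. Finally, $ghh'^{-1} \in K_2$ by (F4).
\end{proof}

For $x \in \O(V)$, let $\nu(x)$ be the minimal rank of $x-\l$ on the natural module, for $\l \in \F$. The next lemma is the only place where we use anything about the given elements.

\begin{lem}\label{l:generic}
Let $x_1, \ldots, x_k \in \O(V)$, let $A$ be a submodule of $V$ generated by $d_0$ vectors, let $U$ be a subspace of dimension $d \geqs 1$, and let $\Phi \colon U \times A \to \E$ be sesquilinear. Put $b = d_0+(k+1)d$ and assume that $\nu(x_i) \geqs 10b$ for all $i$. Then there is an embedding $\phi \colon U \to V$ such that
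\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] $(u\phi,v) = \Phi(u,v)$ for all $u \in U$ and $v \in A$; and
\item[{\rm (ii)}] for each $i$, the sum $A+U\phi+U\phi x_i$ is direct.
\end{itemize}
\end{lem}

\begin{proof}
We choose the images of the vectors in a basis of $U$ one at a time. At a given stage, let $A'$ be generated by $A$, the earlier images, and their images under all the $x_i$. Note that $A'$ is generated by at most $b$ vectors. We need a vector $v$ with a prescribed norm and prescribed inner products with the direct sum of $A$ and the span of the earlier images, such that $v$ and $vx_i$ are linearly independent modulo $A'$ for each $i$.

Let $A''$ be a nondegenerate subspace containing $A'$, of dimension at most $2b$. Choose $v_0 \in A''$ with the prescribed inner products, and a hyperbolic pair $e,f$ orthogonal to $A''$. For each $v_1 \in \la A'',e,f \ra^{\perp}$, there is a scalar $\l$ such that $v_0+v_1+e+\l f$ has the prescribed norm. So the proportion of vectors with the correct norm and inner products is at least $|\E|^{-2b-2} \geqs |\F|^{-4b-4}$.

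Suppose $\E=\F$. If $v$ and $vx_i$ are dependent modulo $A'$, then $v \in A'$ or $v(x_i-\l) \in A'$ for some $\l \in \F$. Each of these $|\F|+1$ conditions defines a subspace of codimension at least $9b$. For linear groups, the same applies to each of the two components of $v$. So the proportion of vectors that fail the independence condition for some $i$ is at most
\[
2k(|\F|+1)|\F|^{-9b} \leqs k|\F|^{3-9b} < |\F|^{-4b-4},
\]
since $b \geqs k+1$. A suitable vector $v$ therefore exists.
\end{proof}

\subsection{The block shift}

Let $\ell$ be odd and let $V_0$ be an orthogonal sum of \emph{blocks} $H_c$, indexed by $c \in \Z/\ell\Z$, each of which is a sum of $m$ hyperbolic planes. Let $t$ be an isometry of $V_0$ of order $\ell$ with $H_ct = H_{c+1}$ for all $c$. It induces an even permutation of the blocks, so $t \in \O(V_0)$. Put
\[
W = H_0 \perp H_1 \perp H_2 \perp H_3.
\]
We show that, after a change of position, powers of $t$ realise any bounded collection of embeddings between independent subspaces. No assumption is made on the inner products between $Y_i$ and the other summands below.

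\begin{lem}\label{l:shift}
Let $s,h \geqs 1$ and assume that $\ell$ is sufficiently large in terms of $s$ and $h$. Let
\[
Y = Y_0 \oplus Y_1 \oplus \cdots \oplus Y_s \oplus Z_1 \oplus \cdots \oplus Z_s
\]
be a direct sum of subspaces of $V_0$, where $\dim Y_0 \leqs hm$ and the $Z_j$ are mutually orthogonal. Let $\s_i \colon Y_i \to Y_0$ and $\pi_j \colon Z_j \to W$ be embeddings, for $1 \leqs i,j \leqs s$. Then there exist $g \in \O(V_0)$ and integers $c_i$ and $c_j'$ such that
\[
vgt^{c_i} = v\s_ig \quad (v \in Y_i), \qquad vgt^{c_j'} = v\pi_j \quad (v \in Z_j).
\]
\end{lem}

\begin{proof}
Let $\s_0$ be the identity on $Y_0$. Put $a_i = 2^{i+2}$ for $0 \leqs i \leqs s$, put $b_j = 2^{s+j+2}$ for $1 \leqs j \leqs s$, and set $D = b_s$. The nonzero differences of these numbers are distinct multiples of $4$. We assume that $\ell \geqs (4h+4)D$.

Given a linear map $\eta \colon Y_0 \to V_0$, define $\psi \colon Y \to V_0$ by
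\[
v\psi = v\s_i\eta\, t^{-a_i} \quad (v \in Y_i,\; 0 \leqs i \leqs s), \qquad v\psi = v\pi_jt^{-b_j} \quad (v \in Z_j).
\]
It suffices to choose $\eta$ so that $\psi$ is an embedding. Indeed, $\dim Y \leqs (s+1)hm+8sm$, so if $\ell$ is large then $\psi$ extends to an element $g \in \O(V_0)$ by (F3), and we can take $c_i = a_i-a_0$ and $c_j' = b_j$.

The subspaces $Wt^{-b_j}$ are mutually orthogonal, so $\psi$ is an embedding on $Z_1 \oplus \cdots \oplus Z_s$. Therefore, $\psi$ preserves inner products and norms provided that the following hold:
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[(a)] $(v\s_i\eta,\, v'\pi_jt^{a_i-b_j}) = (v,v')$ for $v \in Y_i$ and $v' \in Z_j$;
\item[(b)] $(v\s_i\eta\, t^{a_{i'}-a_i},\, v'\s_{i'}\eta) = (v,v')$ for $v \in Y_i$ and $v' \in Y_{i'}$ with $i<i'$;
\item[(c)] $\eta$ preserves inner products and norms.
\end{itemize}
We take $\eta = \eta_1+\eta_2$, where $\eta_1$ deals with (a) and $\eta_2$ deals with (b) and (c).

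The subspaces $Wt^{a_i-b_j}$ are nondegenerate and mutually orthogonal, and they lie in the blocks with index in $[-D,0)$. For each $(i,j)$, condition (a) involves only the component of $\eta$ in $Wt^{a_i-b_j}$, and it can be satisfied because $\s_i$ and $\pi_j$ are injective. So there is a map $\eta_1$, with values in the sum of these subspaces, that satisfies (a).

Let $\{u_{\mu}\}$ be a basis of $Y_0$. For each $\mu$, choose a hyperbolic pair $e_{\mu},f_{\mu}$ in one of the blocks $H_{4D}, H_{8D}, \ldots, H_{4hD}$, in such a way that the pairs are mutually orthogonal. Let $\Delta$ be the set of differences $a_{i'}-a_i$ with $i<i'$, and put
\[
u_{\mu}\eta_2 = e_{\mu} + \sum_{\nu}\theta_{\mu\nu}f_{\nu} + \sum_{d \in \Delta}\sum_{\nu}\theta^{(d)}_{\mu\nu}f_{\nu}t^{-d}
\]
for scalars to be determined. These vectors lie in the blocks with index in $(3D,4hD]$. So $\eta_2$ does not affect (a), and there are no cross terms between $\eta_1$ and $\eta_2$ in (b) or (c). For $d \in \Delta$ we have
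\[
(u_{\mu}\eta_2t^d,\, u_{\nu}\eta_2) = \theta^{(d)}_{\mu\nu}(f_{\nu},e_{\nu}).
\]
Hence $(u\eta t^d,u'\eta)$ can be made equal to any sesquilinear form on $Y_0$, independently for each $d \in \Delta$. Since $d$ determines the pair $(i,i')$, and $\s_i$ and $\s_{i'}$ are injective, we can satisfy (b). The inner products and norms of the vectors $u_{\mu}\eta_2$ depend only on the $\theta_{\mu\nu}$, so by (F2) we can also satisfy (c).

It remains to check that $\psi$ is injective. Let $v \in Y$ have component $v_i$ in $Y_i$. Then $(v\psi,f_{\mu}t^{-a_i})$ is the coefficient of $u_{\mu}$ in $v_i\s_i$. So if $v\psi=0$, then every $v_i$ is zero, and thus $v=0$ because $\psi$ is injective on $Z_1 \oplus \cdots \oplus Z_s$.
\end{proof}

\subsection{Expanding pairs}

\begin{prop}\label{p:cla}
For all $a,k \geqs 1$ there exists $\e>0$ such that the following holds when $n$ is sufficiently large, for every field $\F$. If $x_1, \ldots, x_k \in \O(V)$ satisfy $\nu(x_i) \geqs n/a$, then there exists $y \in \O(V)$ with $\kappa(\O(V),\{x_i,y\}) \geqs \e$ for all $i$.
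\end{prop}

\begin{proof}
Let $\ell$ be an odd integer that is sufficiently large in terms of $a$ and $k$, assume that $n$ is large in terms of $\ell$, and put $m = \lfloor (n-2)/(2\ell+8) \rfloor$. By (F1) we can write
\[
V = B \perp V_0, \quad B = B_0 \perp R,
\]
where $V_0$ is as above and $B_0$ is a sum of four further blocks. Here $\dim R \leqs 2m$, so $\dim B \leqs 10m$. Let $z \in \O(B_0)$ be an involution that interchanges the four blocks of $B_0$ in pairs, and set $y=zt$. Then $z = y^{\ell}$ and $t = y^{\ell+1}$. As before, we are free to replace $(x_1, \ldots, x_k)$ by a simultaneous conjugate. We have $\nu(x_i) \geqs 2m\ell/a$, and every application of Lemma \ref{l:generic} below has $b \leqs Cm$ for a constant $C$ depending only on $k$. So that lemma applies if $\ell$ is large.

The element $z$ has two eigenspaces of equal dimension on $B_0$ or, in characteristic $2$, all of its Jordan blocks have size $2$. So its centraliser in $\O(B_0)$ has order $|\O(B_0)|^{1/2+o(1)}$ as $m \to \infty$. By Lemma \ref{l:conj}, there are absolute constants $J$ and $\e_1>0$, and isometries $\tau_1, \ldots, \tau_J \colon B_0 \to W$, such that the corresponding copies $z_j \in \O(W)$ of $z$ satisfy
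\begin{equation}\label{e:claW}
\kappa(\O(W),\{z_1, \ldots, z_J\}) \geqs \e_1.
\end{equation}

\vs

\noindent \emph{Step 1. Positioning $B$.} By Lemma \ref{l:generic} with $A=0$, together with (F3), we may assume that $B \cap Bx_i = 0$ for all $i$. For $v \in B$, write
\[
vx_i = v\gamma_i + v\b_i \quad \mbox{with $v\gamma_i \in B$ and $v\b_i \in V_0$.}
\]
Then $\b_i$ is injective. Fix a subspace $Y_0$ of $V_0$, of dimension at most $10km$, that contains every $B\b_i$.

\vs

\noindent \emph{Step 2. Auxiliary copies of $B$.} For each pair $(i,j)$ with $i \leqs k$ and $j \leqs J$ in turn, we choose an embedding $\phi_{ij} \colon B \to V$ by Lemma \ref{l:generic}. We take $A$ to be generated by $B$, $Y_0$, all the $Bx_{i'}^{-1}$, and all the earlier subspaces $B\phi_{i'j'}$ and $B\phi_{i'j'}x_{i'}$. The sum of $B$, $Bx_i^{-1}$ and the earlier $B\phi_{i'j'}$ is direct. So we can prescribe that $B\phi_{ij}$ is orthogonal to $B$ and to the earlier $B\phi_{i'j'}$, and that
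\[
(v\phi_{ij},\, v'x_i^{-1}) = (v,\, v'x_i^{-1}) \quad \mbox{for all $v,v' \in B$.}
\]
The last condition says that $v\phi_{ij}x_i$ and $vx_i$ have the same component in $B$. Hence
\begin{equation}\label{e:beta}
v\phi_{ij}x_i = v\gamma_i + v\b_{ij} \quad \mbox{with $v\b_{ij} \in V_0$.}
\end{equation}

Since $v\b_{ij} \equiv v\phi_{ij}x_i$ modulo $B$, part (ii) of Lemma \ref{l:generic} shows that $\b_{ij}$ is injective and that the sum of $Y_0$, all the $B\b_{ij}$ and all the $B\phi_{ij}$ is direct. These subspaces lie in $V_0$, and the $B\phi_{ij}$ are mutually orthogonal. Moreover, both $x_i$ and $\phi_{ij}x_i$ are embeddings of $B$. So \eqref{e:beta} implies that $v\b_{ij} \mapsto v\b_i$ is an embedding $B\b_{ij} \to Y_0$.

\vs

\noindent \emph{Step 3. Transporting $B$.} Apply Lemma \ref{l:shift}, with $s = kJ$ and $h = 10k$, to these embeddings and to the embeddings $B_0\phi_{ij} \to W$ given by $v\phi_{ij} \mapsto v\tau_j$. We obtain $g \in \O(V_0)$ and integers $c_{ij}$ and $c_{ij}'$ such that
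\[
v\b_{ij}gt^{c_{ij}} = v\b_ig \quad (v \in B), \qquad v\phi_{ij}gt^{c_{ij}'} = v\tau_j \quad (v \in B_0).
\]
Put $x_i' = x_i^g$. Since $g$ and $t$ fix $B$ pointwise, for $v \in B$ we have
\[
vx_i't^{-c_{ij}} = (v\gamma_i+v\b_ig)t^{-c_{ij}} = v\gamma_i+v\b_{ij}g = v\phi_{ij}x_ig = (v\phi_{ij}g)x_i'.
\]
Therefore, the element
\[
w_{ij} = x_i'\,t^{-c_{ij}}\,(x_i')^{-1}\,t^{c_{ij}'}
\]
maps $B$ into $V_0$ and agrees with $\tau_j$ on $B_0$. In particular, $z^{w_{ij}} = z_j$.

\vs

\noindent \emph{Step 4. Conclusion.} Fix $i$ and set $S = \{x_i',y\}$. The $w_{ij}$ are words of bounded length in $S$, so $d_S(\O(W))$ is bounded in terms of $a$ and $k$, by \eqref{e:claW} and Lemma \ref{l:d}(i). The same holds for each $\O(Wt^c)$. For $c = 4, \ldots, \ell-1$ in turn, we apply Lemma \ref{l:claprod} with
\[
A_1 = H_c, \quad A_2 = H_{c-3} \perp H_{c-2} \perp H_{c-1}, \quad A_3 = H_0 \perp \cdots \perp H_{c-4},
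\]
noting that $6m \geqs 4m+7$. This shows that $d_S(\O(V_0))$ is bounded. Finally, $w = w_{i1}$ maps $B$ into $V_0$ and $\O(V_0)^w = \O((Bw)^{\perp})$. So Lemma \ref{l:claprod}, with $A_1 = B$, $A_2 = (B+Bw)^{\perp}$ and $A_3 = Bw$, shows that $d_S(\O(V))$ is bounded. The result follows from Lemma \ref{l:d}(ii).
\end{proof}

\section{Groups of Lie type of bounded rank}\label{s:rank}

Here we prove Theorem \ref{t:rank}. In this section, \emph{bounded} means bounded in terms of $r$, and $c$ and $C$ denote positive constants that depend only on $r$ and may change from line to line. We may assume that $|G|$ is large.

Write $G = \bG_{\s}/Z(\bG_{\s})$, where $\bG$ is a simply connected simple algebraic group over $\bar{\F}_p$ and $\s$ is a Steinberg endomorphism. We realise $\bG$ as a group of matrices of determinant $1$ and bounded size, using a fixed integral form for each root system. Up to conjugacy, every Steinberg endomorphism is the composite of a standard Frobenius map $F_{p^e}$ and a map $\tau$, where $\tau$ is a graph automorphism (possibly trivial) or a special isogeny, defined over $\F_p$. We take $\s$ to have this form. Let $q$ be the absolute value of the eigenvalues of $\s$ on the character group, so $q = p^e$ or $p^{e+1/2}$ and
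\[
cq^{\dim \bG} \leqs |G| \leqs Cq^{\dim \bG}.
\]

\subsection{Preliminaries}

We need the following form of the Bourgain--Gamburd criterion. It follows from \cite[Proposition 3.1]{BGGT} (see also \cite[Section 1.4]{Tao}), whose other hypotheses are supplied by the product theorem \cite{BGT1,PS} and the Landazuri--Seitz bounds \cite{LaS}.

\begin{thm}\label{t:machine}
For all $r$, $M$ and $\gamma>0$ there exists $\e>0$ such that the following holds when $|G|$ is sufficiently large. Let $g_1, \ldots, g_M \in G$, let $\mu = \frac{1}{2M}\sum_i(\delta_{g_i}+\delta_{g_i^{-1}})$ and suppose that
\[
\mu^{*n}(H) \leqs |G|^{-\gamma} \quad \mbox{for all proper subgroups $H$ of $G$},
\]
for some even $n \leqs \gamma^{-1}\log |G|$. Then $\kappa(G,\{g_1, \ldots, g_M\}) \geqs \e$.
\end{thm}

We also use a Schwartz--Zippel estimate of the kind proved in \cite[Section 5]{BGGT}.

\begin{lem}\label{l:sz}
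If a polynomial $P$ of degree $D \geqs 1$ in the matrix entries does not vanish identically on $\bG$, then it vanishes on a proportion at most $CD/q$ of $\bG_{\s}$.
\end{lem}

\begin{proof}
The zero set of $P$ in $\bG$ has dimension at most $\dim \bG-1$ and degree at most $CD$. Its $\s$-fixed points form a finite set, cut out by equations of degree at most $Cq$. By B\'{e}zout's theorem there are at most $CDq^{\dim \bG-1}$ of them.
\end{proof}

\begin{lem}\label{l:module}
There is a nontrivial irreducible representation $\rho \colon \bG \to {\rm GL}(V)$, defined over $\F_p$, of bounded dimension and given by polynomials of bounded degree, such that every proper closed subgroup of positive dimension is reducible on $V$.
\end{lem}

\begin{proof}
If $p>\max\{r+1,3\}$, then the adjoint module is irreducible, and a closed subgroup preserves its own Lie algebra. This leaves finitely many groups $\bG$. By \cite{LSe}, each has finitely many classes of maximal closed subgroups $\bH$ of positive dimension.

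Let $N$ be the number of positive roots of $\bG$ and consider the Steinberg module of dimension $p^{eN}$. If $\bH$ acts irreducibly on it, then $\bH^{\circ}$ is reductive, with $N'<N$ positive roots. The weights of the module have size $O(p^e)$, so by Weyl's dimension formula each composition factor for $\bH^{\circ}$ has dimension $O(p^{eN'})$. By Clifford's theorem, this is impossible for large $e$. So a single Steinberg module works for all $\bH$.
\end{proof}

Fix such a representation and put $\chi = \tr\, \rho$.

\begin{lem}\label{l:sub}
There is a set $\Xi \subseteq \bar{\F}_p$ of bounded size such that if $H$ is the preimage in $\bG_{\s}$ of a proper subgroup of $G$, then one of the following holds:
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] $H$ is reducible on $V$.
\item[{\rm (ii)}] $\chi(h) \in \Xi$ for all $h \in H$.
\item[{\rm (iii)}] There exist $\tau$ as above and an integer $e$, with $(\log q)^2 \leqs p^e \leqs q^{1-c}$, such that for every $h \in H$ we have $\chi(\tau(h))^{p^e} = \zeta\chi(h)$ for some scalar $\zeta \in \rho(Z(\bG))$.
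\end{itemize}
\end{lem}

\begin{proof}
Let $\bar{H}$ be the image of $H$ in the adjoint group $\bar{\bG}$. By a theorem of Larsen and Pink \cite[Theorem 0.5]{LP}, either $\bar{H}$ lies in a proper closed subgroup of bounded complexity, or $(\bar{\bG}_F)' \leqs \bar{H} \leqs \bar{\bG}_F$ for some Steinberg endomorphism $F$.

In the first case, the closed subgroup has positive dimension or bounded order. Then either (i) holds by Lemma \ref{l:module}, or each $\chi(h)$ is a sum of $\dim V$ roots of unity of bounded order, which gives (ii).

In the second case, let $q_0$ be the parameter of $F$. Proper subgroups of $G$ have index at least $q^c$ by \cite{LaS}, so $q_0 \leqs q^{1-c}$. By replacing $F$ with a power if necessary, we may also assume that $q_0 \geqs 2(\log q)^2$; we still have $\bar{H} \leqs \bar{\bG}_F$. Now $F$ is conjugate to some $\tau F_{p^e}$ with $q_0/2 \leqs p^e \leqs q_0$. Its lift to $\bG$ multiplies each element of $H$ by a central element, and (iii) follows by taking traces.
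\end{proof}

\subsection{Ping-pong}

Let $K = \bar{\F}_p(T)$, with the ultrametric absolute value $|P| = 2^{\deg P}$. The norm of a matrix over $K$ is the largest absolute value of an entry. Put $M = 2\dim V$ and let $\mathcal{F}$ be the free group on $a_1, \ldots, a_M$.

\begin{prop}\label{p:ping}
Let $x \in \bG$ be noncentral. There exist words $s_1, \ldots, s_M$ of bounded length in two letters, and an element $Y \in \bG(\bar{\F}_p[T^{\pm 1}])$ with entries of bounded degree in $T^{\pm 1}$, such that the homomorphism $w \mapsto w^*$ on $\mathcal{F}$ defined by $a_i^* = \rho(s_i(x,Y))$ has the following properties.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] If $w \ne 1$, then the Laurent polynomial $\tr\, w^*$ has positive degree.
\item[{\rm (ii)}] If $\Lambda$ is a nonzero $K$-linear functional on $\End(V \otimes K)$, then $\Lambda(w^*)=0$ for a proportion at most $C2^{-cL}$ of the reduced words $w$ of length $L$.
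\end{itemize}
\end{prop}

\begin{proof}
Let $\bT$ be a maximal torus of $\bG$. It has only finitely many closed overgroups, and each proper one meets the irreducible variety $x^{\bG}$ in a proper closed subset. So by a suitable choice of $\bT$, we may assume that $\la x,\bT \ra$ is dense in $\bG$.

Let $\l$ be a bounded dominant cocharacter of $\bT$ that separates the weights of $V$, and put $Y = \l(T)$. The image of $\l$ has the same invariant subspaces on $V$ as $\bT$. So the closed subgroup generated by $x$ and this image is irreducible on $V$, and it is therefore equal to $\bG$ by Lemma \ref{l:module}. It follows that $\Gamma = \la x,Y \ra$ is Zariski dense.

Fix a basis of weight vectors for $V$, and label the highest and lowest ones by the indices $+$ and $-$. From now on we identify elements of $\Gamma$ with their matrices under $\rho$.

\vs

\noindent \emph{Step 1. General position.} We claim that there are elements $u_1, \ldots, u_M \in \Gamma$, given by words of bounded length in $x$ and $Y$, such that
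\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[(a)] for $i \ne j$, the four entries of $u_iu_j^{-1}$ in positions $(\pm,\pm)$ are nonzero;
\item[(b)] if $I$ is either half of the index set $\{1, \ldots, M\}$, then the rows labelled $+$ in the $u_i$ ($i \in I$) form a basis, and so do the columns labelled $+$ in the $u_i^{-1}$ ($i \in I$).
\end{itemize}

We choose the $u_j$ one at a time. At each stage, it suffices to avoid the zeros of a bounded number of matrix coefficients of $V$ and $V^*$, each of which is nonzero on $\bG$ by irreducibility. Their product is a nonzero matrix coefficient of a representation $\rho'$ of bounded dimension. The span of the images under $\rho'$ of the words of length at most $L$ in $x^{\pm 1}$ and $Y^{\pm 1}$ increases strictly with $L$ until it is the span of $\rho'(\Gamma)$. By density, the coefficient is therefore nonzero on some word of length at most $(\dim \rho')^2$. This proves the claim; the argument is a linear version of the escape lemma in \cite{EMO}.

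Let $E_{++}$ be the matrix unit in position $(+,+)$. By (b), if $I$ and $I'$ are halves of the index set, then the matrices $u_i^{-1}E_{++}u_j$ with $i \in I$ and $j \in I'$ form a basis of $\End(V \otimes K)$. The entries of the $u_i^{\pm 1}$ are Laurent polynomials of bounded degree in $T^{\pm 1}$. So, using Cramer's rule for the last condition, there is a bounded $\Theta \geqs 2$ such that
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item the matrices $u_i^{\pm 1}$ and $u_iu_j^{-1}$ have norm at most $\Theta$;
\item the entries in (a) have absolute value at least $\Theta^{-1}$;
\item with respect to each of the above bases, the coordinates of every matrix unit have absolute value at most $\Theta$.
\end{itemize}
Fix a bounded integer $N$ with $2^N>\Theta^5$, put $\eta = \Theta^22^{-N}$ and define $s_i = u_i^{-1}Y^Nu_i$.

\vs

\noindent \emph{Step 2. Leading terms.} For a sign $\e$, the matrix $D_{\e} = Y^{\e N}$ is diagonal. Its $(\e,\e)$-entry has absolute value at least $2^N$, and all its other entries are smaller by a factor of at least $2^N$. If $w = a_{i_1}^{\e_1} \cdots a_{i_L}^{\e_L}$ is a nontrivial reduced word, then
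\[
w^* = u_{i_1}^{-1}X_wu_{i_L}, \quad \mbox{where} \quad X_w = D_{\e_1}(u_{i_1}u_{i_2}^{-1})D_{\e_2} \cdots (u_{i_{L-1}}u_{i_L}^{-1})D_{\e_L}.
\]
We claim that the $(\e_1,\e_L)$-entry $\xi_w$ of $X_w$ satisfies $|\xi_w| \geqs 2^N$, and that every other entry has absolute value at most $\eta|\xi_w|$.

This is clear if $L=1$. For $L>1$, write $X_w = X_{w'}AD_{\e_L}$, where $w'$ is obtained by deleting the last letter and $A = u_{i_{L-1}}u_{i_L}^{-1}$. The $(\e_{L-1},\e_L)$-entry of $A$ has absolute value at least $\Theta^{-1}$; note that if $i_{L-1} = i_L$, then $A=1$ and $\e_{L-1} = \e_L$. Since $\eta\Theta<\Theta^{-1}$, induction shows that the $(\e_1,\e_L)$-entry of $X_{w'}A$ has absolute value at least $|\xi_{w'}|/\Theta$, while $X_{w'}A$ has norm at most $\Theta|\xi_{w'}|$. This gives the bound on $|\xi_w|$, and also the bound on all entries outside column $\e_L$. By deleting the first letter instead, we obtain the bound on all entries outside row $\e_1$. The claim follows.

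To prove (i), we may assume that $w$ is cyclically reduced. Then the $(\e_L,\e_1)$-entry of $u_{i_L}u_{i_1}^{-1}$ has absolute value at least $\Theta^{-1}$, and so
\[
|\tr\, w^*| = |\tr(X_wu_{i_L}u_{i_1}^{-1})| \geqs |\xi_w|/\Theta > 1.
\]

\vs

\noindent \emph{Step 3. Escape from hyperplanes.} Scale $\Lambda$ so that the largest absolute value that it takes on a matrix unit is $1$. For any halves $I$ and $I'$, there exist $i \in I$ and $j \in I'$ with $|\Lambda(u_i^{-1}E_{++}u_j)| \geqs \Theta^{-1}$. If $w$ is any reduced word that begins with $a_i$ and ends with $a_j$, then by Step 2 the matrix $\xi_w^{-1}w^*-u_i^{-1}E_{++}u_j$ has norm at most $\eta\Theta^2<\Theta^{-1}$. Hence $\Lambda(w^*) \ne 0$.

For letters $b$ and $b'$, count the reduced words $w$ of length $L$ that do not begin with $b$, do not end with $b'$, and satisfy $\Lambda(w^*)=0$. Let $Z_L$ be the maximum of this number over all $b$, $b'$ and $\Lambda \ne 0$. There are $(2M-1)^2$ possibilities for the first and last letters of $w$. By choosing $I$ and $I'$ to avoid $b$ and $b'$, we see that at least one of them does not occur. For each of the others, the middle part of $w$ satisfies a condition of the same form. Therefore
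\[
Z_L \leqs \left((2M-1)^2-1\right)Z_{L-2}
\]
for $L \geqs 3$. The number of words in (ii) is at most $4M^2Z_{L-2}$, out of a total of $2M(2M-1)^{L-1}$, and the result follows.
\end{proof}

\subsection{Non-concentration}

\begin{proof}[Proof of Theorem \ref{t:rank}]
Lift $x$ to a noncentral element of $\bG_{\s}$ and let $y \in \bG_{\s}$ be uniformly random. Take $s_1, \ldots, s_M$ and $Y$ as in Proposition \ref{p:ping}. For $w \in \mathcal{F}$, let $w[y]$ be the element obtained by substituting $s_i(x,y)$ for $a_i$. Let $n$ be the least even integer with $n \geqs \log q$, put $D = (\dim V)^2$, and let $w_1, \ldots, w_D$ be independent products of $n$ uniformly random letters $a_i^{\pm 1}$, chosen independently of $y$.

Each step of such a product increases its reduced length with probability at least $3/4$. So with probability at least $1-Cq^{-c}$, every $w_j$ has reduced length at least $n/4$. Moreover, $w_j$ is uniformly distributed among the reduced words of its length. By Proposition \ref{p:ping}(ii), the probability that $w_j^*$ lies in the span of $w_1^*, \ldots, w_{j-1}^*$ is at most $Cq^{-c}$. Hence, with probability at least $1-Cq^{-c}$, we have $w_1 \ne 1$ and the matrices $w_1^*, \ldots, w_D^*$ are linearly independent over $K$.

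Fix words with these properties. We bound the probability that $w_1[y], \ldots, w_D[y]$ all lie in a subgroup $H$ as in Lemma \ref{l:sub}, considering the three cases in turn.

In case (i), the matrices $\rho(w_j[y])$ do not span $\End(V)$, so the determinant of the $D \times D$ matrix formed by their entries vanishes. This is a polynomial in $y$ of degree at most $Cn$, and it is nonzero at $Y$. By Lemma \ref{l:sz}, it vanishes with probability at most $Cn/q$.

In case (ii), one of the polynomials $\chi(w_1[y])-\xi$ with $\xi \in \Xi$ vanishes. They are nonzero at $Y$ by Proposition \ref{p:ping}(i), so this also has probability at most $Cn/q$.

In case (iii), one of the polynomials
\[
\chi(\tau(w_1[y]))^{p^e} - \zeta\chi(w_1[y])
\]
vanishes. There are at most $C\log q$ of them, and each has degree at most $Cnq^{1-c}$. When we evaluate at $Y$, the first term is zero or has degree in $T$ divisible by $p^e$, whereas the second has positive degree at most $Cn<(\log q)^2 \leqs p^e$. So each polynomial is nonzero on $\bG$, and by Lemma \ref{l:sz} this case has probability at most $Cnq^{-c}\log q$.

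Let $\mu_y$ be the measure in Theorem \ref{t:machine} defined by the images in $G$ of the elements $s_i(x,y)$, and let $m(y)$ be the maximum of $\mu_y^{*n}(H)$ over all proper subgroups $H$ of $G$. For a given $y$, the probability that the images of all the $w_j[y]$ lie in a common proper subgroup is at least $m(y)^D$. So we have shown that the expected value of $m(y)^D$ is at most $Cq^{-c}$. By Markov's inequality,
\[
m(y) \leqs q^{-c/2D}
\]
with probability at least $1-Cq^{-c/2}$. For such an element $y$, Theorem \ref{t:machine} shows that the Kazhdan constant of the elements $s_i(x,y)$ is bounded away from zero. The words $s_i$ have bounded length, so the same is true of $\kappa(G,\{x,y\})$.
\end{proof}

\section{Proofs of the remaining results}\label{s:final}

\begin{proof}[Proof of Theorem \ref{t:spread}]
If $x \in A_n$ moves fewer than $n/a$ points, then any $a$ conjugates of $x$ have a common fixed point. Similarly, if $G$ is classical and a lift $\hat{x}$ of $x$ satisfies $\nu(\hat{x})<n/a$, then any $a$ conjugates of $\hat{x}$ have a common eigenvector. In both cases $\a(x)>a$. So Propositions \ref{p:alt} and \ref{p:cla} handle the alternating and classical groups for which $n$ is sufficiently large in terms of $a$ and $k$, noting that Kazhdan constants do not decrease on passing to a quotient.

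With finitely many exceptions, the remaining simple groups are groups of Lie type of rank bounded in terms of $a$ and $k$. For these, Theorem \ref{t:rank} shows that a random element $y$ works with probability at least $1-Ck|G|^{-c}$, which is positive when $|G|$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The upper bound is Proposition \ref{p:upper}. For each $a$, Theorem \ref{t:spread} with $k=1$ bounds $\kappa(x)$ away from zero for all elements with $\a(x)=a$, apart from those in finitely many groups. In these groups $\kappa(x)>0$ by Theorem \ref{t:star}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cubic}]
For large $n$, the group $A_n$ contains an involution that moves at least $n-3$ points. Similarly, $\O(V)$ contains an involution $x$ with $\nu(x) \geqs n/3$, obtained by interchanging four blocks of the largest possible dimension in pairs. So Propositions \ref{p:alt} and \ref{p:cla} apply with $a=3$ and $k=1$. For the remaining groups we take any involution $x$ and apply Theorem \ref{t:rank}, or Theorem \ref{t:star}(i) in finitely many cases. Since $G$ is not dihedral, $y$ is not an involution, and so the Cayley graph with respect to $\{x,y,y^{-1}\}$ is cubic.
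\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dom}]
Take $\e$, $c$ and $C$ as in Theorem \ref{t:rank}, and let $S$ consist of $\gamma = \lceil 2/c \rceil$ independent random elements of $G$. The probability that some nontrivial $x$ satisfies $\kappa(G,\{x,y\})<\e$ for all $y \in S$ is at most $C^{\gamma}|G|^{1-c\gamma}$, which is less than $1$ when $|G|$ is large. For the finitely many remaining groups, we take $S=G$, use Theorem \ref{t:star}(i) and adjust the constants.
\end{proof}

\end{document}
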